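\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[british]{babel}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
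\newcommand{\sT}{\mathsf{T}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dint}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Kol}{Kol}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{\bfseries Fluctuations of tail-trivial\\ random measures in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
It is shown that in hyperbolic space the zero-one law implies the central limit theorem. Consider an isometry-invariant random structure in $\HH^d$, $d\geq 2$, with trivial tail $\sigma$-field, and any non-degenerate random measure with locally finite second moments which is constructed from it in a covariant way. Then the mass of a ball of radius $R$, centred and divided by its mean absolute deviation, converges to a non-degenerate Gaussian distribution as $R\to\infty$. No Poisson structure, mixing rate, stabilization or variance estimate is assumed. The result thus covers all such functionals of Poisson point processes, of Hermitian determinantal processes and of extremal Gibbs processes, and its Euclidean analogue is false. The variance divided by the volume of the ball always has a limit in $(0,\infty]$. If this limit is finite, the usual normalization by the standard deviation may be used. If it is infinite, variance can be lost, and Poisson processes of spheres are shown to reproduce the limiting variance $1/2$ known for horospheres. The main tool is a normal approximation bound in terms of a single second-order quantity, with a constant that depends only on the dimension.

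\smallskip\noindent
\textbf{Keywords.} Central limit theorem, determinantal point process, Dirichlet form, Gibbs point process, hyperbolic stochastic geometry, invariant random measure, tail triviality.

\smallskip\noindent
\textbf{MSC 2020.} Primary 60D05, 60F05; Secondary 43A90, 60F20, 60G55, 60G57.
\end{abstract}

\section{Introduction and motivation}

One of the basic questions of stochastic geometry is whether a geometric quantity, accumulated over a large window, has Gaussian fluctuations. In the hyperbolic space $\HH^d$ the answers known so far vary from model to model. Herold, Hug and Th\"ale \cite{HHT} found that the surface area of a Poisson hyperplane process in a large ball is asymptotically normal only if $d\leq3$; see \cite{BHT} for flats of other dimensions. Kabluchko, Rosen and Th\"ale \cite{KRT} identified the non-Gaussian limit for $d\geq4$ and extended the picture to $\lambda$-geodesic hyperplanes. For horospheres they discovered a second anomaly: the standardized surface area has a Gaussian limit, but of variance $1/2$. Non-Gaussian limits also occur for zeros of hyperbolic Gaussian analytic functions \cite{BN}. On the positive side, there are central limit theorems for Boolean models \cite{HLS}, for sums of localizing scores of a Poisson point process \cite{TY}, and for the number of points of certain determinantal processes \cite{FL}. Each of these uses special structure of the model or quantitative control of its dependencies.

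This raises the question of what is really needed for a central limit theorem in $\HH^d$. Our answer is that, apart from invariance and second moments, a zero-one law is enough. Suppose that every event which can be decided outside arbitrarily large balls has probability zero or one. Let $\xi$ be any non-degenerate, locally square-integrable random measure that depends covariantly on the model, and let $S_R$ be the mass it assigns to a ball of radius $R$. We prove in Theorem \ref{thm:clt} that
\begin{equation}\label{eq:intro}
\frac{S_R-\EE S_R}{\sqrt{\pi/2}\;\EE|S_R-\EE S_R|}\xrightarrow{D}N,\qquad\text{as }R\to\infty,
\end{equation}
where $N$ is standard Gaussian. The dependence of $\xi$ on the model is only required to be measurable. So a non-Gaussian limit, like that of \cite{KRT}, is possible only if the model carries randomness at infinity. Loss of variance can occur even when the tail is trivial, but it disappears under the normalization \eqref{eq:intro}.

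In Euclidean space there is no such theorem. A Poisson process of balls with heavy-tailed volumes is generated by a tail-trivial marked point process, and the number of balls covering a point has all moments. Nevertheless, its integral over large windows has stable limits \cite{KLNS}. Even for orthonormal stationary sequences, an arbitrarily fast rate of strong mixing does not imply the central limit theorem \cite{Herrndorf}.

We know of three earlier results which are close in spirit. The normalization in \eqref{eq:intro} was used by Dehling, Denker and Philipp \cite{DDP} for mixing sequences. Peligrad and Wu \cite{PW} showed that the Fourier transform of a square-integrable stationary sequence with trivial remote past is asymptotically normal at almost every frequency. The simpler half of our theorem, in which the variance is of volume order, is related to this, because the spherical transform of a large hyperbolic ball is spread over all frequencies. In the other half, $S_R$ is an approximate eigenfunction of the Laplacian as a function of the centre of the ball. Here the closest result is that of Backhausz and Szegedy \cite{BS}, extended in \cite{DM}. It says that almost eigenvectors of random regular graphs, and hence those arising as factors of independent labels on a regular tree, are close to Gaussian waves with some variance in $[0,1]$. Their proof rests on entropy inequalities for trees. Our Theorem \ref{thm:approx} concerns only the bottom of the spectrum, but it holds in all dimensions and for all tail-trivial models, it is quantitative, and its Gaussian approximation is never degenerate.

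The proofs use the dynamics that resamples the model in a ball, given what lies outside. Such a dynamics exists for every invariant model, and it is ergodic if the tail is trivial. We interpolate along its semigroup, as is done in the Malliavin--Stein method \cite{LPS}; compare also the arguments for mixing and conditionally centred fields in \cite{Bolthausen,CJ}. The usual difficulty is to show that a random quadratic variation is concentrated. We observe that in hyperbolic space a truncated version of it is almost superharmonic, and we combine this with non-amenability through an energy estimate for a Feynman--Kac equation.

The results are stated in Section \ref{sec:results}. Section \ref{sec:background} contains the deterministic estimates, Section \ref{sec:dynamics} constructs the dynamics, and the theorems are proved in Section \ref{sec:proofs}. In Section \ref{sec:comparison} we return to $\lambda$-geodesic hyperplanes and the variance $1/2$.

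\paragraph{Notation and terminology.} We fix $d\geq2$ and put $\rho:=(d-1)/2$. The space $\HH^d$ has curvature $-1$, distance $d_h$ and volume $\vol$, and $\dint x$ refers to integration with respect to $\vol$. The closed ball of radius $R$ around $x$ is $B_R(x)$, and $B_R:=B_R(\bo)$ for a fixed origin $\bo$. We write $G$ for the group of orientation-preserving isometries, $K$ for the stabilizer of $\bo$, and $\fint$ for an average. The imaginary unit is $\ii$, convergence in distribution is $\xrightarrow{D}$, the Kolmogorov distance is $d_{\Kol}$, and $N$ is a standard Gaussian random variable. A norm without index is an $L^2$-norm. The constants $c,C\in(0,\infty)$ depend only on $d$ and may change from line to line.

\section{Models and results}\label{sec:results}

\subsection{Invariant configurations and covariant measures}

All we need to know about a model is which events can be observed in which region.

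\begin{definition}
An \emph{invariant configuration} is a standard Borel probability space $(\Omega,\cF,\PP)$ with a jointly measurable, measure-preserving action of $G$ and with sub-$\sigma$-fields $\cF(B)$, indexed by the Borel sets $B\subset\HH^d$, such that
\[
\cF(B)\subset\cF(B')\ \text{ if } B\subset B',\qquad g\cF(B)=\cF(gB)\ \text{ for } g\in G,\qquad \sigma\Big(\bigcup_{n\in\NN}\cF(B_n)\Big)=\cF.
\]
It is \emph{tail-trivial} if every event in $\bigcap_{n\in\NN}\cF(\HH^d\setminus B_n)$ has probability $0$ or $1$.
\end{definition}

The standard case is the law of an invariant marked point process, random measure or continuous random field, with $\cF(B)$ generated by the restriction to $B$.

\begin{definition}
A \emph{covariant measure} is a random measure $\xi$ on $\HH^d$, defined on $\Omega$, which satisfies $\xi(g\omega,gB)=\xi(\omega,B)$ for all $g,\omega,B$ and $\EE\xi(B_1)^2<\infty$, or a difference of two such measures. We put
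\[
S_R:=\xi(B_R),\qquad R>0,
\]
and call $\xi$ \emph{non-degenerate} if $\Var S_r>0$ for at least one $r>0$.
\end{definition}

\begin{example}
The following invariant point processes are tail-trivial.
\begin{enumerate}[(i)]
\item Poisson point processes on $\HH^d$ with independent marks, by Kolmogorov's zero-one law.
\item Invariant determinantal processes whose kernel is a Hermitian, locally trace class, positive contraction \cite{BQS,Lyons,OO}. This includes the zeros of the power series with independent standard complex Gaussian coefficients \cite{PV}.
\item Invariant Gibbs processes that are extremal among all Gibbs processes with the same specification \cite{Preston}. There is no restriction on temperature or activity, so critical points are included.
\end{enumerate}
In each case $\xi$ may be the point process itself, the length measure of a geometric graph, or the Hausdorff measure on a skeleton of the Voronoi tessellation, as long as $\EE\xi(B_1)^2<\infty$. It may also be non-local, such as the length measure of a minimal spanning forest or the volume restricted to the unbounded components of a Boolean model.
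\end{example}

\subsection{The central limit theorem}

Our first result describes the variance.

\begin{theorem}\label{thm:var}
Let $\xi$ be a non-degenerate covariant measure of a tail-trivial invariant configuration. Then the limit
\[
v(\xi):=\lim_{R\to\infty}\frac{\Var S_R}{\vol(B_R)}
\]
exists and belongs to $(0,\infty]$.
\end{theorem}

For general invariant random measures, Bj\"orklund and Byl\'ehn \cite{BB} proved that the upper limit of this quotient is positive. Our proof uses the same spectral representation, together with the fact that tail triviality makes the spectrum absolutely continuous. We now state the main result.

\begin{theorem}\label{thm:clt}
Let $\xi$ be a non-degenerate covariant measure of a tail-trivial invariant configuration, and put $b_R:=\sqrt{\pi/2}\;\EE|S_R-\EE S_R|$. Then
\[
\frac{S_R-\EE S_R}{b_R}\xrightarrow{D}N,\qquad\text{as }R\to\infty.
\]
Moreover, the following holds.
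\begin{enumerate}[(i)]
\item If $v(\xi)<\infty$, then $b_R^2\sim\Var S_R$, so that $(S_R-\EE S_R)/\sqrt{\Var S_R}\xrightarrow{D}N$.
\item If $v(\xi)=\infty$, then $b_R^2/\vol(B_R)\to\infty$, and there is a constant $c_\xi<\infty$ such that for all large $R$
\[
d_{\Kol}\Big(\frac{S_R-\EE S_R}{b_R},N\Big)\leq c_\xi\Big(\frac{\vol(B_R)}{b_R^2}\Big)^{1/90}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Second moments are needed, since a Poisson process with heavy-tailed weights has stable limits. Tail triviality cannot be dropped, by the non-central limit theorem of \cite{KRT}. In case (ii), $b_R$ cannot in general be replaced by the standard deviation, see Proposition \ref{prop:spheres}.
\end{remark}

\subsection{Normal approximation of covariant fields}

Behind part (ii) is an inequality that involves no limit. Let $\cI$ be the $\sigma$-field of $K$-invariant events, let $\cH:=L^2(\Omega,\cI,\PP)$, and let $\cH_0$ be the subspace of centred variables. Each $X\in\cH$ is the value at $\bo$ of the covariant random field
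\[
X(x,\omega):=X(g^{-1}\omega),\qquad x=g\bo\in\HH^d.
\]
For instance, $S_R$ corresponds to $x\mapsto\xi(B_R(x))$. Let $Af(x):=\fint_{B_1(x)}f(y)\,\dint y$, and let $\alpha\in(0,1)$ be the norm of $A$ on $L^2(\HH^d)$. We define the \emph{deficit} $\delta(X)$ of $X\in\cH_0$ by
\begin{equation}\label{eq:deficit}
\delta(X)^2:=\alpha\,\EE X^2-\fint_{B_1}\EE[X(\bo)X(x)]\,\dint x .
\end{equation}
We shall see that the right-hand side is non-negative if the tail is trivial. The next theorem says that only nearly Gaussian variables come close to equality.

\begin{theorem}\label{thm:approx}
There is a constant $C$, depending only on $d$, such that for every tail-trivial invariant configuration and every non-zero $X\in\cH_0$, with $b(X):=\sqrt{\pi/2}\;\EE|X|$,
\[
\|X\|_{3/2}\leq C\big(b(X)+\delta(X)\big)\qquad\text{and}\qquad
d_{\Kol}\Big(\frac{X}{b(X)},N\Big)\leq C\Big(\frac{\delta(X)}{b(X)}\Big)^{1/45}.
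\]
\end{theorem}

We have not tried to optimize the exponents. What matters for Theorem \ref{thm:clt} is that the ratio $\|X\|/b(X)$ does not enter the bounds.

\section{Background material on spherical means}\label{sec:background}

\subsection{Spherical functions}\label{subsec:spherical}

For $t\geq0$ let $\varphi_t$ be the radial solution of $\Delta\varphi=-(\rho^2+t^2)\varphi$ with value $1$ at the origin, written as a function of the radius. For $r>0$ put
\[
M_rf(x):=\int_{B_r(x)}f(y)\,\dint y,\qquad y_r(t):=\int_{B_r}\varphi_t(d_h(\bo,x))\,\dint x .
\]
We use the following classical facts, see \cite[Chapter IV]{Helgason1} and \cite[Chapter III]{Helgason2}.
\begin{itemize}
\item If $\Delta f=-(\rho^2+t^2)f$, then $M_rf=y_r(t)f$. If $f$ is harmonic, then $Af=f$.
\item One has $|\varphi_t(r)|\leq\varphi_0(r)\leq C(1+r)e^{-\rho r}$.
\item The operator $\sT:=(-\Delta-\rho^2)^{1/2}$ on $L^2(\HH^d)$ has purely absolutely continuous spectrum $[0,\infty)$, and $M_r=y_r(\sT)$.
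\end{itemize}
In particular, $A=\widehat A(\sT)$ with $\widehat A:=y_1/\vol(B_1)$, and $\alpha=\widehat A(0)$.

In the upper half-space model with height coordinate $x_1$ we have $\Delta x_1^s=s(s-2\rho)x_1^s$ for complex $s$. Put $\kappa(x,y):=(y_1/x_1)^\rho$. If $y$ is uniformly distributed in $B_1(x)$, then $\kappa(x,y)$ takes values in $[e^{-\rho},e^\rho]$, and its law has no atoms and does not depend on $x$. The mean value properties give
\begin{equation}\label{eq:kappa}
\fint_{B_1(x)}\kappa\,\dint y=\alpha,\qquad \fint_{B_1(x)}\kappa^2\,\dint y=1,\qquad
\fint_{B_1(x)}\kappa\cos\Big(\frac t\rho\log\kappa\Big)\,\dint y=\widehat A(t).
\end{equation}
This confirms that $\alpha<1$, and shows that
\begin{equation}\label{eq:Ahat}
|\widehat A(t)|<\alpha\qquad\text{and}\qquad\alpha-\widehat A(t)\leq C\min(t^2,1)\qquad\text{for all }t>0.
\end{equation}

\subsection{The spherical transform of a ball}

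We need estimates for $z_R(t):=y_R(t)/\sinh^\rho R$ that are uniform in both variables.

\begin{lemma}\label{lem:ball}
There are measurable functions $m:(0,\infty)\to(0,\infty)$ and $\vartheta:(0,\infty)\to\RR$ and a number $t_0>0$ such that
\begin{enumerate}[(i)]
\item $z_R(t)-m(t)\cos(tR+\vartheta(t))\to0$ as $R\to\infty$, for every $t>0$;
\item $|z_R(t)|\leq Cm(t)$ and $m(t)\leq C/t$ for all $R,t>0$;
\item $m(t)^2\leq C\int_1^2z_r(t)^2\,\dint r$ for $t\geq t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t>0$ and let primes denote derivatives in $R$. Integrating the equation for $\varphi_t$ over $B_R$ gives $y''-2\rho\coth(R)\,y'+(\rho^2+t^2)y=0$, that is,
\[
z''+(t^2-V)z=0,\qquad V(R):=\frac{\rho(\rho+1)}{\sinh^2R}.
\]
Put $E:=(z')^2+(t^2-V)z^2$. As $R\to0$ we have $z=O(R^{\rho+1})$ and $z'=O(R^\rho)$, so $E(0+)=0$. Moreover $E'=-V'z^2\geq0$, and $|z_R(t)|\leq z_R(0)\leq C\min(R^{\rho+1},R)$. Hence $E$ increases to a limit in $(0,C]$, which we call $t^2m(t)^2$. This gives $m(t)\leq C/t$.

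The function $(z'+\ii tz)e^{-\ii tR}$ has derivative $Vze^{-\ii tR}$, which is integrable at infinity. So the function converges, and its limit has modulus $tm(t)$. This proves (i).

Define $R_1<R_2$ by $V(R_1)=t^2$ and $V(R_2)=t^2/2$. On $[R_2,\infty)$ we have $z^2\leq E/(t^2-V)\leq2m(t)^2$. On $[R_1,R_2]$ we have $|z'|\leq tm(t)$, and this interval has length at most $\sinh R_2=C/t$. On $(0,R_1]$ the function $z$ is positive and increasing, because this is true near $0$ and $z''=(V-t^2)z$. This proves (ii).

Finally, let $t\geq t_0:=\sqrt{2V(1)}$. On $[1,\infty)$ the function $E/(t^2-V)$ has derivative $V'(z')^2/(t^2-V)^2\leq0$ and limit $m(t)^2$. Thus $m(t)^2\leq z^2+2(z')^2/t^2$ there. We integrate this against a fixed smooth probability density $\zeta$ with support in $(1,2)$. Since
\[
\int\zeta\,(z')^2\,\dint R=\int\Big(\zeta\,(t^2-V)+\frac{\zeta''}{2}\Big)z^2\,\dint R
\]
by integration by parts, (iii) follows.
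\end{proof}

\subsection{A superharmonicity estimate}

The function $x_1^\rho$ is an eigenfunction at the bottom of the spectrum, and its square is harmonic. The next lemma is a stable version of this fact. For $u\in\RR$ put
\[
\chi(u):=2\big(\sqrt{1+u^2}-1\big),\qquad\psi(u):=\min(u^4,|u|).
\]
One checks directly that
\begin{equation}\label{eq:chi}
\tfrac12\min(u^2,|u|)\leq\chi(u)\leq\min(u^2,2|u|),\quad|\chi(u)-u^2|\leq u^4,\quad(\chi')^2\leq4\chi,\quad0\leq\chi''\leq2.
\end{equation}

\begin{lemma}\label{lem:super}
For real-valued $u\in L^2(\HH^d)$ define $\cR u(x):=\big(\fint_{B_1(x)}(u(y)-\kappa(x,y)u(x))^2\,\dint y\big)^{1/2}$. Then
\begin{equation}\label{eq:ground}
\|\cR u\|^2\leq C\big(\alpha\|u\|^2-\langle Au,u\rangle\big),
\end{equation}
and pointwise
\begin{equation}\label{eq:super}
A\big(\chi(u)\big)-\chi(u)\leq-c\,\psi(u)+C\sqrt{\chi(u)}\,\cR u+(\cR u)^2.
\end{equation}
\end{lemma}

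\begin{proof}
Expanding the square and using \eqref{eq:kappa} and $\kappa(y,x)=1/\kappa(x,y)$, we obtain the usual ground state representation
\[
\int_{\HH^d}\fint_{B_1(x)}\frac{(u(y)-\kappa(x,y)u(x))^2}{\kappa(x,y)}\,\dint y\,\dint x=2\big(\alpha\|u\|^2-\langle Au,u\rangle\big).
\]
This implies \eqref{eq:ground}. Now fix $x$ and write $u(y)=\kappa u(x)+r(y)$ for $y\in B_1(x)$. Taylor's formula and \eqref{eq:chi} give
\[
\chi(u(y))\leq\chi(\kappa u(x))+C\sqrt{\chi(u(x))}\,|r(y)|+r(y)^2 .
\]
The function $w\mapsto\chi(\sqrt w)$ has second derivative $-\frac12(1+w)^{-3/2}$. We expand it around $w=u(x)^2$. Since $\kappa^2$ has mean $1$ and positive variance, we get
\[
\fint_{B_1(x)}\chi(\kappa u(x))\,\dint y\leq\chi(u(x))-\frac{c\,u(x)^4}{(1+e^{2\rho}u(x)^2)^{3/2}}\leq\chi(u(x))-c\,\psi(u(x)).
\]
The last two displays and the Cauchy--Schwarz inequality yield \eqref{eq:super}.
\end{proof}

\section{The resampling dynamics}\label{sec:dynamics}

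In this section and the next we fix a tail-trivial invariant configuration. The operators $M_r$ and $A$ act on $\cH$ through the associated fields, for example $M_rX=\int_{B_r}X(x)\,\dint x$. They are bounded. They are also self-adjoint, because any two points of $\HH^d$ are interchanged by an element of $G$. In this notation $\delta(X)^2=\langle(\alpha-A)X,X\rangle$.

\subsection{The Dirichlet form}

Let $\cG_n:=\cF(\HH^d\setminus B_n)$. Let $\QQ_n$ be the law of a pair $(\omega,\omega^*)$, where $\omega$ has law $\PP$ and $\omega^*$ is drawn from the conditional law $\PP(\,\cdot\mid\cG_n)(\omega)$. We put $\QQ:=\sum_{n\geq1}c_n\QQ_n$, with weights $c_n$ proportional to $e^{-dn}$ and of sum $1$. Then $\QQ$ is symmetric and both of its marginals equal $\PP$. Define the measures
\[
\nu:=\dint x\otimes\QQ\quad\text{on }\HH^d\times\Omega^2,\qquad\mu:=\dint\tau\otimes\nu\quad\text{on }(0,\infty)\times\HH^d\times\Omega^2 .
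\]
The operators $M_r$, $A$, $\sT$ and $\cR$ act on $L^2(\nu)$ and $L^2(\mu)$ in the variable $x$.

The following convention is used throughout. Inside a $\nu$-integral, a variable $X\in\cH$ stands for the function $X(x,\omega)$. We write $X^*$ for $X(x,\omega^*)$ and put $DX:=X^*-X$. The same applies to families $(X_\tau)_{\tau>0}$ inside $\mu$-integrals. Thus $DX$ is the effect at $x$ of resampling a ball around the origin. Let
\[
\cE(X,Y):=\int DX\,DY\,\dint\nu,\qquad\cE(X):=\cE(X,X),
\]
on the domain of all $X\in\cH$ with $DX\in L^2(\nu)$. For complex-valued variables $\cE$ is extended bilinearly. Lipschitz functions of finitely many elements of the domain are again in the domain.

\begin{lemma}\label{lem:form}
The form $\cE$ is a Dirichlet form on $\cH$, and $\cE(X)=0$ if and only if $X$ is constant. The associated non-negative self-adjoint operator $L$ commutes with every $M_r$.
\end{lemma}

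\begin{proof}
If $X_j\to X$ in $\cH$, then $DX_j\to DX$ in $L^2(\nu)$ on $B\times\Omega^2$ for each bounded $B$. So $\cE$ is closed. It is Markovian, because $|Df(X)|\leq|DX|$ for every $1$-Lipschitz function $f$. Next, note that
\begin{equation}\label{eq:condvar}
\cE(X)=2\sum_{n\geq1}c_n\int_{\HH^d}\EE\Var\big(X(x)\mid\cG_n\big)\,\dint x .
\end{equation}
If $X\in\cH$ is $\cF(B_k)$-measurable, then $X(x)$ is $\cG_n$-measurable for $x\notin B_{n+k}$. Hence $\cE(X)\leq2\|X\|^2\sum_nc_n\vol(B_{n+k})<\infty$. Such variables are dense in $\cH$. Indeed, for any $X\in\cH$ the variables $\EE[X\mid\cF(B_k)]$ belong to $\cH$, since $K$ preserves $\cF(B_k)$, and they converge to $X$.

If $\cE(X)=0$, then by \eqref{eq:condvar} there is a point $x$ with $X(x)=\EE[X(x)\mid\cG_n]$ almost surely for all $n$. By reverse martingale convergence and tail triviality, $X(x)$ is constant, and so is $X$.

Finally, $DM_rX=M_rDX$, and $M_r$ is bounded and self-adjoint on both $\cH$ and $L^2(\nu)$. So $M_r$ preserves the domain of $\cE$ and $\cE(M_rX,Y)=\cE(X,M_rY)$. For $X$ in the domain of $L$ this reads $\cE(M_rX,Y)=\langle M_rLX,Y\rangle$, which is the last assertion.
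\end{proof}

Tail triviality will be used only through this lemma. By the spectral theorem, $e^{-\tau L}X\to\EE X$ in $\cH$ as $\tau\to\infty$. For $X\in\cH_0$ we define
\[
\cU X(\tau,x,\omega,\omega^*):=\big(De^{-\tau L}X\big)(x,\omega,\omega^*).
\]
Since $\frac{\dint}{\dint\tau}\|e^{-\tau L}X\|^2=-2\cE(e^{-\tau L}X)$, we have
\begin{equation}\label{eq:isometry}
\int(\cU X)^2\,\dint\mu=\frac12\|X\|^2\qquad\text{and}\qquad\cU M_r=M_r\cU .
\end{equation}
Consequently, for $u=\cU X$,
\begin{equation}\label{eq:deficitU}
\delta(X)^2=2\big(\alpha\|u\|^2-\langle Au,u\rangle\big)\geq0,
\end{equation}
as was claimed after \eqref{eq:deficit}.

\subsection{Spectral representation}

By \eqref{eq:isometry}, $\cU\cH_0$ is a closed subspace of $L^2(\mu)$ which is invariant under all $M_r$. The heat kernel is an $L^1$-limit of linear combinations of indicators of balls. So the subspace is invariant under the heat semigroup, and therefore under all bounded measurable functions of $\sT$. We use $\cU$ to transfer this functional calculus to $\cH_0$. Then $M_r=y_r(\sT)$ on $\cH_0$, and the spectral measure $\sigma_W$ of every $W\in\cH_0$ is absolutely continuous.

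The covariance $\EE[W(x)W(x')]$ depends only on $r=d_h(x,x')$. Differentiating the identity $\langle M_rW,W\rangle=\int y_r\,\dint\sigma_W$ shows that it equals $\int\varphi_t(r)\,\sigma_W(\dint t)$ for almost every $r$. Hence, for almost all $x,x'$,
\begin{equation}\label{eq:cov}
|\EE[W(x)W(x')]|\leq\varphi_0(d_h(x,x'))\,\|W\|^2,\qquad W\in\cH_0 .
\end{equation}

For a covariant measure $\xi$ we shall work with the variables
\[
X_R:=\frac{S_R-\EE S_R}{\sinh^\rho R}\in\cH_0 ,
\]
noting that $\vol(B_R)/\sinh^{2\rho}R$ converges to a positive constant. The measure $\sigma$ in the next lemma plays the role of the diffraction measure of \cite{BB}.

\begin{lemma}\label{lem:spectral}
There are $f_n\in\cH_0$, $n\in\NN$, and an absolutely continuous measure $\sigma$ on $[0,\infty)$ such that $\sigma_{f_n}$ is the restriction of $\sigma$ to $[0,n]$ and
\begin{equation}\label{eq:fn}
\id_{[0,n]}(\sT)X_R=z_R(\sT)f_n\qquad\text{for all }R>0 .
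\end{equation}
In particular, $X_R$ has spectral measure $z_R^2\,\dint\sigma$. Moreover,
\begin{equation}\label{eq:finite}
\int\min(t^2,1)\,m(t)^2\,\sigma(\dint t)<\infty\qquad\text{and}\qquad\sup_{R>0}\delta(X_R)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
By Fubini's theorem, $M_rS_R=\int\vol(B_r\cap B_R(y))\,\xi(\dint y)$, which is symmetric in $r$ and $R$. Therefore $z_r(\sT)X_R=z_R(\sT)X_r$. Given $n$, choose $r$ so small that $z_r>0$ on $[0,n]$, and put $f_n:=(\id_{[0,n]}/z_r)(\sT)X_r$. Then \eqref{eq:fn} holds. It follows that $f_n$ does not depend on $r$ and that $f_n=\id_{[0,n]}(\sT)f_{n+1}$. So the measures $\sigma_{f_n}$ are restrictions of a single locally finite measure $\sigma$.

The integral in \eqref{eq:finite} is finite over $(0,t_0]$ by Lemma \ref{lem:ball} (ii). Over $(t_0,\infty)$ it is at most $C\int_1^2\|X_r\|^2\,\dint r$ by Lemma \ref{lem:ball} (iii). This is finite, as $B_2$ is covered by finitely many unit balls. The bound on $\delta(X_R)^2=\int(\alpha-\widehat A)z_R^2\,\dint\sigma$ now follows from \eqref{eq:Ahat} and Lemma \ref{lem:ball} (ii).
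\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{A characteristic function estimate}

The following proposition is the main step of the paper.

\begin{proposition}\label{prop:key}
Let $X\in\cH_0$ and $\delta:=\delta(X)$. There is a number $a\in[0,1]$ such that
\[
\big|\EE e^{\ii\theta X}-(1-a)^{\theta^2}\big|\leq C\theta^4\big(a^{3/4}\delta^{1/2}+\delta^2\big)\qquad\text{for all }\theta\geq2 .
\]
\end{proposition}

\begin{proof}
Put $X_\tau:=e^{-\tau L}X$ and $u:=\cU X$, and fix $\eps>0$.

\medskip\noindent\emph{Step 1: A Feynman--Kac equation.} We have $\chi(u)\in L^1(\mu)$. By the Radon--Nikodym theorem there is an integrable function $q\geq0$ on $(0,\infty)\times(\Omega,\cI)$ such that $\int W\chi(u)\,\dint\mu=\int_0^\infty\EE[W_\tau q_\tau]\,\dint\tau$ for all bounded measurable $W$ on this space. We approximate $q$ in $L^1$, within $\eps$, by a bounded function $\tilde q\geq0$ which is a step function of $\tau$ and vanishes for large $\tau$. Then
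\begin{equation}\label{eq:qtilde}
\Big|\int_0^\infty\EE[W_\tau\tilde q_\tau]\,\dint\tau-\int W\chi(u)\,\dint\mu\Big|\leq\eps\qquad\text{whenever }|W|\leq1 .
\end{equation}
Let $F_\tau\in\cH$ be the solution of
\[
\partial_\tau F_\tau=-LF_\tau-\tilde q_\tau F_\tau,\qquad F_0=1 .
\]
It is obtained by composing finitely many semigroups. Each of them belongs to a Dirichlet form, namely $\cE$ plus a bounded non-negative potential, and hence is sub-Markovian \cite[Theorem 1.4.1]{FOT}. Thus $0\leq F_\tau\leq1$. The curve $F_\tau$ is continuous in $\cH$. Except at finitely many times it is continuously differentiable and lies in the domain of $L$. As $\tau\to\infty$ it converges to a constant, which we call $1-a$. Since $\frac{\dint}{\dint\tau}\EE F_\tau=-\EE[\tilde q_\tau F_\tau]$, we get from \eqref{eq:qtilde} that
\begin{equation}\label{eq:mass}
\int F\chi(u)\,\dint\mu\leq a+\eps .
\end{equation}

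\medskip\noindent\emph{Step 2: An energy estimate.} We claim that
\begin{equation}\label{eq:beta}
\beta:=\int(DF)^2\,\dint\mu+\int F^2\psi(u)\,\dint\mu\leq C\big(\sqrt{a+\eps}\;\delta+\delta^2+\eps\big).
\end{equation}
The function $J(\tau):=\langle F_\tau,(1-A)F_\tau\rangle$ is non-negative, vanishes at $0$, and satisfies
\[
J'(\tau)=-2\cE\big(F_\tau,(1-A)F_\tau\big)-2\,\EE\big[\tilde q_\tau F_\tau\,(1-A)F_\tau\big].
\]
The operator $A$ commutes with $D$ and has norm $\alpha$ on $L^2(\nu)$, so $\cE(F_\tau,(1-A)F_\tau)\geq(1-\alpha)\cE(F_\tau)$. Moreover, $2F_\tau\cdot AF_\tau\leq F_\tau^2+A(F_\tau^2)$ pointwise. Therefore
\[
J'(\tau)\leq-2(1-\alpha)\cE(F_\tau)+\EE\big[\tilde q_\tau\,(A-1)(F_\tau^2)\big].
\]
We integrate over $\tau$, apply \eqref{eq:qtilde}, and move $A$ to the other factor by Fubini's theorem. This gives
\[
2(1-\alpha)\int(DF)^2\,\dint\mu\leq\eps+\int F^2\,\big(A(\chi(u))-\chi(u)\big)\,\dint\mu .
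\]
By \eqref{eq:ground} and \eqref{eq:deficitU}, $\int(\cR u)^2\,\dint\mu\leq C\delta^2$. So \eqref{eq:super}, the Cauchy--Schwarz inequality and \eqref{eq:mass} bound the last integral by
\[
-c\int F^2\psi(u)\,\dint\mu+C\sqrt{a+\eps}\;\delta+C\delta^2 .
\]
This proves \eqref{eq:beta}.

\medskip\noindent\emph{Step 3: Interpolation.} Let $\theta\geq2$ and $p:=\theta^2$, and put $H_\tau:=e^{\ii\theta X_\tau}$ and $\Psi(\tau):=\EE[H_\tau F_\tau^p]$. Then $\Psi(0)=\EE e^{\ii\theta X}$ and $\Psi(\infty)=(1-a)^p$. The function $(x,f)\mapsto e^{\ii\theta x}f^p$ has bounded first and second derivatives on $\RR\times[0,1]$. Hence, except at finitely many times,
\[
-\Psi'(\tau)=\ii\theta\,\cE(X_\tau,H_\tau F_\tau^p)+p\,\cE(F_\tau,H_\tau F_\tau^{p-1})+p\,\EE[\tilde q_\tau H_\tau F_\tau^p].
\]
For $k\in\{p-1,p\}$ we have $D(HF^k)=HF^k(e^{\ii\theta u}-1)+H^*D(F^k)$. Integrating over $\tau$ and using \eqref{eq:qtilde}, we obtain $|\Psi(0)-\Psi(\infty)|\leq p\eps+\int(I_1+I_2+I_3+I_4)\,\dint\mu$, where
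\begin{align*}
I_1&:=F^p\,\big|\ii\theta u(e^{\ii\theta u}-1)+\theta^2\chi(u)\big|,& I_2&:=\theta\,|u|\,|D(F^p)|,\\
I_3&:=p\,F^{p-1}\,|DF|\,|e^{\ii\theta u}-1|,& I_4&:=p\,|DF|\,|D(F^{p-1})| .
\end{align*}
In $I_1$ the terms of order $u^2$ cancel. Put $\bar F:=\max(F,F^*)$, so that $|D(F^p)|\leq\min(p\bar F|DF|,\bar F^2)$. Treating the cases $|u|\leq1$ and $|u|>1$ separately and using \eqref{eq:chi}, we find
\begin{align*}
I_1&\leq C\theta^3F^2\min(|u|^3,|u|)\leq C\theta^3F^2\sqrt{\chi(u)\psi(u)},\\
I_2+I_3&\leq C\theta^3\Big(\bar F\sqrt{\chi(u)}\,|DF|+\bar F^2\sqrt{\chi(u)\psi(u)}\Big),\\
I_4&\leq\theta^4(DF)^2 .
\end{align*}
Interchanging $\omega$ and $\omega^*$ preserves $\mu$ and $|u|$. Hence $\int\bar F^2\chi(u)\,\dint\mu\leq2(a+\eps)$ and $\int\bar F^2\psi(u)\,\dint\mu\leq2\beta$. The Cauchy--Schwarz inequality now yields
\[
\big|\EE e^{\ii\theta X}-(1-a)^{\theta^2}\big|\leq C\theta^4\big(\sqrt{(a+\eps)\beta}+\beta+\eps\big).
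\]
The number $a$ depends on $\eps$ but not on $\theta$. We insert \eqref{eq:beta} and let $\eps\to0$ along a sequence for which $a$ converges. Since $\sqrt a\,\delta\leq\max(a^{3/4}\delta^{1/2},\delta^2)$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

Put $w(\theta):=1-\EE\cos(\theta X)$. We first show that
\begin{equation}\label{eq:w}
w(\theta)\leq C\theta^{5/3}\quad\text{for all }\theta>0,\qquad\text{provided that }\EE|X|\leq1\text{ and }\delta(X)\leq1 .
\end{equation}
Apply Proposition \ref{prop:key} to $sX$, where $s>0$, with $\theta=2$ and $\theta=4$. By Young's inequality both errors are at most $a/2+Cs^2$. Thus
\[
w(2s)\leq\tfrac92a+Cs^2\qquad\text{and}\qquad w(4s)\geq1-(1-a)^{16}-\tfrac12a-Cs^2 .
\]
Since $w(4s)\leq4s$ and $1-(1-a)^{16}\geq a$, the second inequality gives $a\leq8s+Cs^2$. So there is $s_0>0$, depending only on $d$, such that $a\leq1/240$ if $s\leq s_0$. In that case $1-(1-a)^{16}\geq16a-120a^2\geq\frac{31}2a$. Hence $w(4s)\geq15a-Cs^2$, and
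\[
w(2s)\leq\tfrac3{10}\,w(4s)+Cs^2,\qquad 0<s\leq s_0 .
\]
For $g(\theta):=w(\theta)\theta^{-5/3}$ this implies $g(\theta/2)\leq\frac3{10}2^{5/3}g(\theta)+C$ for $\theta\leq4s_0$. As $\frac3{10}2^{5/3}<1$ and $g\leq C$ on $[2s_0,\infty)$, iteration proves \eqref{eq:w}.

Now $\EE|X|^{3/2}$ is a constant multiple of $\int_0^\infty w(\theta)\theta^{-5/2}\,\dint\theta$. Under the conditions in \eqref{eq:w} it is therefore bounded by $C$. The first assertion of the theorem follows by homogeneity.

For the second assertion we may assume that $\EE|X|=1$ and that $\delta:=\delta(X)$ is smaller than a suitable constant. Note that $\delta>0$, by \eqref{eq:Ahat} and the absolute continuity of $\sigma_X$. Put $s:=\delta^{1/18}$. We apply Proposition \ref{prop:key} to $sX$ with parameter $\theta/s$, and define $\gamma\in[0,\infty]$ by $1-a=e^{-\gamma s^2/2}$. This gives
\[
\big|\EE e^{\ii\theta X}-e^{-\gamma\theta^2/2}\big|\leq Cs^{-8}\delta^{1/2}=Cs,\qquad2s\leq\theta\leq1/s .
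\]
Since $|\EE e^{\ii\theta X}-1|\leq\theta$, the choice $\theta=1/2$ shows that $\gamma\leq C$. Using these two bounds for $\theta\leq2s$, we arrive at
\begin{equation}\label{eq:cfclose}
\big|\EE e^{\ii\theta X}-e^{-\gamma\theta^2/2}\big|\leq C\min(\theta,s),\qquad0\leq\theta\leq1/s .
\end{equation}
To identify $\gamma$, use $\EE|X|=\frac2\pi\int_0^\infty w(\theta)\theta^{-2}\,\dint\theta$ and the same formula for $\sqrt\gamma N$. By \eqref{eq:w} and \eqref{eq:cfclose},
\[
\big|1-\sqrt{2\gamma/\pi}\big|\leq C\int_0^{s^{3/5}}\theta^{-1/3}\,\dint\theta+C\int_{s^{3/5}}^{1/s}\frac s{\theta^2}\,\dint\theta+C\int_{1/s}^\infty\frac{\dint\theta}{\theta^2}\leq Cs^{2/5}.
\]
So $\gamma$ is bounded away from $0$, and $d_{\Kol}(\sqrt\gamma N,\sqrt{\pi/2}\,N)\leq Cs^{2/5}$. Finally, Esseen's smoothing inequality \cite[Section XVI.3]{Feller} and \eqref{eq:cfclose} give
\[
d_{\Kol}(X,\sqrt\gamma N)\leq C\int_0^{1/s}\big|\EE e^{\ii\theta X}-e^{-\gamma\theta^2/2}\big|\,\frac{\dint\theta}\theta+Cs\leq Cs\log(1/s).
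\]
Since $s^{2/5}=\delta^{1/45}$, the proof is complete.\qed

\subsection{Proof of Theorem \ref{thm:var}}

Let $\sigma$ be the measure from Lemma \ref{lem:spectral}, and put
\[
\Sigma:=\frac12\int m^2\,\dint\sigma\in[0,\infty].
\]
As $\xi$ is non-degenerate, $\sigma\neq0$ and hence $\Sigma>0$. Let $I\subset(0,\infty)$ be an interval with $\int_Im^2\,\dint\sigma<\infty$. By Lemma \ref{lem:ball} and dominated convergence,
\[
\int_Iz_R^2\,\dint\sigma=\frac12\int_Im(t)^2\big(1+\cos(2tR+2\vartheta(t))\big)\,\sigma(\dint t)+o(1).
\]
This tends to $\frac12\int_Im^2\,\dint\sigma$ by the Riemann--Lebesgue lemma, because $\sigma$ is absolutely continuous. We take $I=(0,\infty)$ if $\Sigma<\infty$, and $I=[1/n,n]$ with large $n$ otherwise. In both cases we obtain
\begin{equation}\label{eq:varlimit}
\lim_{R\to\infty}\|X_R\|^2=\Sigma .
\end{equation}
Thus $v(\xi)$ exists and is a positive constant multiple of $\Sigma$.\qed

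\subsection{Proof of Theorem \ref{thm:clt} (i)}\label{subsec:finite}

Suppose that $\Sigma<\infty$. We show that
\begin{equation}\label{eq:cltfinite}
X_R\xrightarrow{D}\sqrt\Sigma\,N .
\end{equation}
Together with \eqref{eq:varlimit} this implies $\EE|X_R|\to\sqrt{2\Sigma/\pi}$, and hence all assertions of the theorem in this case.

Fix $\theta\in\RR$. Put $u_R:=\cU X_R$, $H_\tau:=\exp(\ii\theta e^{-\tau L}X_R)$, $\Psi(\tau):=\EE H_\tau$ and $W_\tau:=H_\tau-\Psi(\tau)$. As in Step 3 above, now without the factor $F$,
\[
\Psi'(\tau)=-\ii\theta\int u_RH\,(e^{\ii\theta u_R}-1)\,\dint\nu=\theta^2\,\Psi(\tau)\int u_R^2\,\dint\nu+r(\tau),
\]
where the integrands are taken at time $\tau$ and
\[
|r(\tau)|\leq\theta^2\Big|\int Wu_R^2\,\dint\nu\Big|+(2\theta^2+|\theta|^3)\int u_R^2\min(|u_R|,1)\,\dint\nu .
\]
We solve this linear equation, using $\Psi(\infty)=1$ and \eqref{eq:isometry}, and get
\[
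\big|\EE e^{\ii\theta X_R}-e^{-\theta^2\|X_R\|^2/2}\big|\leq\int_0^\infty|r(\tau)|\,\dint\tau .
\]
It is therefore enough to prove that, as $R\to\infty$,
\begin{equation}\label{eq:two}
\int u_R^2\min(|u_R|,1)\,\dint\mu\to0\qquad\text{and}\qquad\int_0^\infty\Big|\int Wu_R^2\,\dint\nu\Big|\,\dint\tau\to0 .
\end{equation}

To this end we approximate $u_R$, uniformly in $R$. The operators $Z_R:=z_R(\sT)(\alpha-A)$ have norm at most $C$ on $L^2(\mu)$, by \eqref{eq:Ahat} and Lemma \ref{lem:ball} (ii). Given $\eps\in(0,1)$, choose $I=[1/n,n]$ with $\int_{I^c}m^2\,\dint\sigma\leq\eps^2$, and put $Y:=\big(\id_I/(\alpha-\widehat A)\big)(\sT)f_n$. By \eqref{eq:fn} we have $Z_RY=\id_I(\sT)X_R$, so $\|X_R-Z_RY\|\leq C\eps$. Next choose $k\in\NN$ and a bounded function $U_0$ which vanishes unless $\tau\leq k$ and $x\in B_{k-1}$, such that $\|\cU Y-U_0\|\leq\eps$. Then $U:=(\alpha-A)U_0$ is bounded and vanishes unless $\tau\leq k$ and $x\in B_k$, and
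\[
v_R:=Z_RU_0=\frac{M_RU}{\sinh^\rho R}\qquad\text{satisfies}\qquad\|u_R-v_R\|\leq C\eps\quad\text{for all }R .
\]
Recall that $|W|\leq2$ and that $\|u_R\|$ is bounded. If we replace $u_R$ by $v_R$ and keep $W$, both expressions in \eqref{eq:two} thus change by $O(\eps)$, uniformly in $R$. So it suffices to prove \eqref{eq:two} for $v_R$.

The first assertion holds because $\|v_R\|_\infty\to0$ while $\|v_R\|$ is bounded. For the second we expand the square $(M_RU)^2$ and find
\[
\Big|\int Wv_R^2\,\dint\nu\Big|\leq\id\{\tau\leq k\}\,\frac{\|U\|_\infty^2}{\sinh^{2\rho}R}\int_{B_k}\int_{B_k}\EE\Big|\int_{B_R(y)\cap B_R(y')}W_\tau(x)\,\dint x\Big|\,\dint y\,\dint y' .
\]
Apply \eqref{eq:cov} to the real and imaginary parts of $W_\tau$. Since $\EE|W_\tau|^2\leq1$, the expectation is at most
\[
\Big(\int_{B_{R+k}}\int_{B_{R+k}}\varphi_0(d_h(x,x'))\,\dint x\,\dint x'\Big)^{1/2}.
\]
This is $o(\vol(B_{R+k}))=o(\sinh^{2\rho}R)$, because $\varphi_0$ is bounded and vanishes at infinity. The bound does not depend on $\tau$, and \eqref{eq:two} follows.\qed

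\subsection{Proof of Theorem \ref{thm:clt} (ii)}

Suppose that $\Sigma=\infty$. We shall prove that
\begin{equation}\label{eq:diverge}
\lim_{R\to\infty}\|X_R\|_{3/2}=\infty .
\end{equation}
This suffices. Indeed, $\delta(X_R)$ is bounded by \eqref{eq:finite}. So the first inequality of Theorem \ref{thm:approx} shows that $b(X_R)=b_R/\sinh^\rho R\to\infty$, and the second then gives the bound on the Kolmogorov distance.

To prove \eqref{eq:diverge} we test $X_R$ against variables to which part (i) applies. For $n\in\NN$ let $T_n:=1-(A/\alpha)^n$. This self-adjoint operator has norm at most $2$ on $\cH_0$. Its norm on $\cH$ and on bounded variables is at most $K_n:=1+\alpha^{-n}$. Let $A\xi$ be the covariant measure with density $x\mapsto\xi(B_1(x))/\vol(B_1)$. Since $M_RS_1=M_1S_R$, we have $(A\xi)(B_R)=AS_R$. Hence $Y_R:=T_nX_R$ are the normalized ball masses of the covariant measure $T_n\xi$. For this measure the constant $\Sigma$ becomes
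\[
\Sigma_n:=\frac12\int\big(1-(\widehat A/\alpha)^n\big)^2m^2\,\dint\sigma .
\]
By \eqref{eq:Ahat} and \eqref{eq:finite} we have $0<\Sigma_n<\infty$, and $\Sigma_n\to\infty$ by Fatou's lemma.

Fix $n$. We apply \eqref{eq:varlimit} and \eqref{eq:cltfinite} to $T_n\xi$ and to $T_n^2\xi$. It follows that $Y_R\xrightarrow{D}Y:=\sqrt{\Sigma_n}\,N$ with convergence of second moments, and that $T_nY_R$ converges in distribution to a centred Gaussian variable of variance at most $4\Sigma_n$.

Write $[y]_k:=\max(-k,\min(y,k))$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\EE\big(Y_R\,[Y_R]_k\big)=\EE\big(X_R\;T_n[Y_R]_k\big)\leq\|X_R\|_{3/2}\,\big\|T_n[Y_R]_k\big\|_3 .
\end{equation}
The variable $T_n[Y_R]_k$ is bounded by $K_nk$, so truncation at this level does not change it. The difference $\Gamma:=T_n[Y_R]_k-[T_nY_R]_{K_nk}$ therefore satisfies $|\Gamma|\leq2K_nk$ and $\|\Gamma\|\leq K_n\|Y_R-[Y_R]_k\|$. Consequently,
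\[
\limsup_{R\to\infty}\big\|T_n[Y_R]_k\big\|_3\leq2\sqrt{\Sigma_n}\,\|N\|_3+\big(2K_n^3\,k\,\|Y-[Y]_k\|^2\big)^{1/3}.
\]
The last term tends to $0$ as $k\to\infty$, since $Y$ is Gaussian. Letting first $R\to\infty$ and then $k\to\infty$ in \eqref{eq:holder}, we obtain
\[
\liminf_{R\to\infty}\|X_R\|_{3/2}\geq\frac{\sqrt{\Sigma_n}}{2\|N\|_3}.
\]
As $n$ was arbitrary, \eqref{eq:diverge} follows.\qed

\section{Comparison with \texorpdfstring{$\lambda$}{lambda}-geodesic hyperplanes}\label{sec:comparison}

The $\lambda$-geodesic hyperplanes studied in \cite{KRT} are the complete totally umbilic hypersurfaces of normal curvature $\lambda\in[0,1]$. Such a hypersurface is determined by its part outside any ball. So the tail $\sigma$-field of a Poisson process of them contains every event, and Theorem \ref{thm:clt} does not apply. For $\lambda<1$ and $d\geq4$ its conclusion is indeed false, by \cite{KRT}.

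The remaining totally umbilic hypersurfaces, those with $\lambda>1$, are spheres. A Poisson process of spheres is a marked Poisson point process and is covered by our results. We now show that it can lose variance in the same way as the horosphere process. We take $d=3$, where the formulas are simplest.

Let $\zeta\geq1$ be a random variable such that $\PP(\zeta>r)$ is regularly varying at infinity with index $-\gamma$, where $\gamma\in[0,1)$. Consider the Poisson process of pairs $(x,r)\in\HH^3\times[1,\infty)$ with intensity measure $\dint x\,\sinh^{-2}(r)\,\PP(\zeta\in\dint r)$. Let $\xi$ be the sum of the surface measures of the spheres $\partial B_r(x)$.

\begin{proposition}\label{prop:spheres}
The measure $\xi$ satisfies the assumptions of Theorem \ref{thm:clt}, and
\[
\frac{S_R-\EE S_R}{\sqrt{\Var S_R}}\xrightarrow{D}2^{(\gamma-1)/2}\,N,\qquad\text{as }R\to\infty .
\]
In particular, every limiting variance in $[1/2,1)$ occurs, and the value $1/2$ is obtained for slowly varying tails.
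\end{proposition}

\begin{proof}
We adapt the decomposition used for horospheres in \cite{KRT}. First, $\EE S_R=4\pi\vol(B_R)<\infty$. The spheres contained in $B_R$ contribute
\[
16\pi^2\,\EE\big[\sinh^2(\zeta)\vol(B_{R-\zeta})\id\{\zeta\leq R\}\big]=O(e^{2R})
\]
to the variance. A sphere of radius $r$ whose centre has distance $r-s$ from $\bo$ crosses $\partial B_R$ if and only if $-R<s<\min(R,2r-R)$. By the hyperbolic law of cosines, its area inside $B_R$ is then
\[
f_R(r,s)=2\pi\,\frac{\sinh r}{\sinh(r-s)}\,(\cosh R-\cosh s).
\]
The pairs $(r,s)$ have intensity $4\pi\sinh^2(r-s)\sinh^{-2}(r)\,\dint s\,\PP(\zeta\in\dint r)$. Thus the crossing spheres with $s$ in an interval $I(r)$ contribute
\[
16\pi^3\,\EE\int_{I(\zeta)}(\cosh R-\cosh s)^2\,\dint s=16\pi^3\cosh^2(R)\,\big(\EE|I(\zeta)|+O(1)\big)
\]
to the variance. In particular, $\EE S_1^2<\infty$.

Let $S_R^-$ and $S_R^+$ be the contributions of the crossing spheres with $s<0$ and $s>0$, respectively. Put $\ell(R):=\EE\min(\zeta,R)$. By Karamata's theorem, $\ell$ is regularly varying with index $1-\gamma>0$. The full range of $s$ has length $2\min(r,R)$, and its negative part has length $2\min(r,R/2)$. Hence
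\[
\Var S_R\sim32\pi^3\cosh^2(R)\,\ell(R)\qquad\text{and}\qquad\frac{\Var S_R^-}{\Var S_R}\sim\frac{\ell(R/2)}{\ell(R)}\to2^{\gamma-1}.
\]
For $s<0$ we have $f_R\leq2\pi\cosh R=o\big((\Var S_R^-)^{1/2}\big)$. So all cumulants of order at least $3$ of the standardized variable $S_R^-$ tend to zero, and it converges in distribution to $N$. For $s>0$ we have $\sinh(r-s)\leq e^{-s}\sinh r$, which gives $\EE S_R^+\leq8\pi^2\cosh R$. After centring and division by $\sqrt{\Var S_R}$, both $S_R^+$ and the contribution of the spheres contained in $B_R$ therefore tend to zero in probability. This completes the proof.
\end{proof}

In this example $b_R^2/\Var S_R\to2^{\gamma-1}$. The missing part of the variance is due to rare large spheres that surround the origin. They inflate the standard deviation, but asymptotically they affect neither the distribution nor the mean absolute deviation.

\end{document}
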